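\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathscr F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title[The critical Burgers equation with white noise]{On the critical Burgers equation\\ with space-time white noise}
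\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Burgers equation with half-Laplacian dissipation and additive space-time white noise is a scaling critical singular stochastic PDE. We prove that on the circle, for every fixed strength of the nonlinearity, its smooth approximations converge globally in time to a limit that does not depend on the approximation. The limit is adapted to the noise and is not Gaussian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Models of fluctuating media often involve forces so rough that the nonlinear terms have no classical meaning. If the nonlinearity becomes weak on small scales, the equation is called subcritical, and a solution theory is supplied by regularity structures \cite{Hairer} or paracontrolled distributions \cite{GIP}. In a critical equation the nonlinearity is equally strong on all scales. There is no general theory for such equations, and the first question is whether their natural approximations converge.

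We answer this question for
\begin{equation}\label{eq:main}
\partial_tu+\partial_x(u^2/2)+\nu\Lambda u=\xi,\qquad u(0)=u_0\in L^\infty(\T),
\end{equation}
where $\T=\R/\mathbb Z$, $\Lambda=(-\partial_x^2)^{1/2}$, $\nu>0$, and $\xi$ is space-time white noise. Coefficients in front of the flux and the noise can be absorbed into $\nu$ by rescaling $u$ and $t$, so small $\nu$ means strong coupling. The change of variables $u(t,x)\to u(\lambda t,\lambda x)$ preserves all terms of \eqref{eq:main} in law. The solution of the linear equation is logarithmically correlated, so $u^2$ is not defined.

Without noise, \eqref{eq:main} is the critical Burgers equation, which is globally regular \cite{KNS}. With noise, the known results concern dissipation $\Lambda^\gamma$ in the subcritical range $\gamma>1$. The case $\gamma=2$ goes back to \cite{BCJ,DDT}, and Brze\'zniak and Debbi \cite{BD} proved global well-posedness for $\gamma>3/2$. Recently, Ji \cite{Ji} obtained global a priori estimates which, for this noise, cover $\gamma>5/4$. Zhang, Luo, and Yin \cite{ZLY} study weak dissipation in Sobolev spaces and conjecture an admissible range of parameters, whose endpoint for white noise is $\gamma=1$. We know of no earlier convergence result for \eqref{eq:main}, even for large $\nu$.

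Other critical equations have been treated by tuning the coupling to zero with the cutoff \cite{CSZ,CGT}, by using an invariant Gaussian measure \cite{GJ}, or by convex integration, which produces non-unique solutions \cite{HZZ}. For $\nu=0$, \eqref{eq:main} is related to minimizing curves in a Brownian potential. Otto, Palmieri, and Wagner \cite{OPW,OP} showed that all scales contribute equally to the action of these curves.

Our result is that, for every $\nu>0$, the solutions with mollified noise converge in $L^p(\Omega;C^{-\alpha})$ on every bounded time interval (Theorem~\ref{thm:main}). The coupling is fixed, no counterterm is added, and the limit does not depend on the mollifier. Its spatial averages against mean-zero test functions are nondegenerate and have tails bounded by $Ce^{-\lambda^3/C}$, so they are not Gaussian (Theorem~\ref{thm:nongauss}). We construct the solution as a limit and do not give an intrinsic characterization of it.

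Let us describe the argument informally. The primitive of an approximate solution solves a Hamilton--Jacobi equation. Let $S^1,S^2$ be the solution operators for two approximations driven by the same noise. Suppose that on a time scale $\sigma$ we know
\[
-a'\sigma\le S^2_\sigma\phi-S^1_\sigma\phi\le a\sigma
\]
for a large class of data $\phi$. We want $a+a'$ to be small. A priori estimates give such bounds with $a+a'$ a power of $\log(1/\sigma)$, however far apart the two cutoffs are.

Take a larger scale $\tau$, and let $\mu\tau$ be a median of $S^2_\tau0-S^1_\tau0$. One of $a-\mu$ and $a'+\mu$, say the first, is at least $(a+a')/2$. A Cameron--Martin shift can flatten the data. Hence, away from large shocks, a positive fraction of all points see a rate not much larger than $\mu$. The difference of two solutions is carried by backward characteristics, and these might avoid the favourable points. However, $\Lambda$ makes the characteristics jump, independently of the noise. Since $\Lambda$ has order one, a jump of length $R\tau$ occurs within time $\tau$ with probability of order $1/R$, whatever $\tau$ is. Thus $a+a'$ shrinks by a factor $1-O(1/R)$, and we repeat this over many more than $R$ scales.

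Several ingredients have earlier versions. The Malliavin derivative of a viscous conservation law solves the linearized equation, see Karlsen and Storr\o sten \cite[\S 3.2]{KS}. We combine this with Galilean invariance to get an exponential estimate that is uniform in the cutoff. Galilean invariance and convexity have been used to locate characteristics and polymers in \cite{BQS,BCK,DEHP}. Improving optimal comparison constants between two candidate limits is the strategy of Gwynne and Miller \cite{GM} for the Liouville metric. Our use of jumps is a probabilistic form of Silvestre's oscillation argument \cite{Sil}.

Section~\ref{sec:frame} sets up the problem, and Section~\ref{sec:visc} contains the uniform estimates. Convergence is proved in Section~\ref{sec:conv} and non-Gaussianity in Section~\ref{sec:ng}. The standard tools that we use are listed in Section~\ref{sec:app}.

\section{Solution framework}\label{sec:frame}

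Write $\xi=\partial_tW$, where $W$ is a cylindrical Wiener process on $L^2(\T)$ with filtration $\{\F_t\}$. A \emph{regularization of order} $\eps\in(0,1/4)$ is a pair $(\rho,\kappa)$, where $\rho$ is a smooth probability density supported in $[-\eps,\eps]$ and $0<\kappa\le\eps$. Let $u^{\rho,\kappa}$ solve
\begin{equation}\label{eq:reg}
du+\partial_x(u^2/2)\,dt=\cL u\,dt+\rho*dW,\qquad \cL=\kappa\partial_x^2-\nu\Lambda,\qquad u(0)=u_0.
\end{equation}
For $0<\alpha<1$, the norm $\|v\|_{-\alpha}$ of $C^{-\alpha}$ is $|\langle v,1\rangle|$ plus the $(1-\alpha)$-H\"older seminorm of a primitive of $v-\langle v,1\rangle$.

\begin{definition}\label{def:sol}
A solution of \eqref{eq:main} is an adapted process $u$, continuous in $C^{-\alpha}$ for every $\alpha\in(0,1)$, such that for all such $\alpha$ and all $T,p<\infty$,
\[
\lim_{\eps\downarrow0}\ \sup_{(\rho,\kappa)\text{ of order }\eps}\ \sup_{t\le T}\E\|u^{\rho,\kappa}(t)-u(t)\|_{-\alpha}^p=0 .
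\]
\end{definition}

\begin{remark}
There is at most one solution. The convergence is uniform in $\kappa$, so it also holds if the viscosity is removed before the mollifier.
\end{remark}

We first remove the mean of the noise. Put $\beta(t)=\langle W(t),1\rangle$ and $B(t)=\int_0^t\beta$. Then $u(t,x+B(t))-\beta(t)$ solves \eqref{eq:reg} with the noise $dW(t,\cdot+B(t))-d\beta$. This noise is cylindrical on the mean-zero space $L^2_0(\T)$, is independent of $\beta$, and does not depend on $(\rho,\kappa)$. We may therefore assume that $W$ is cylindrical on $L^2_0(\T)$.

Let $V(t)$ be the mean-zero primitive of $\rho*W(t)$. Then $u=h_x$, where
\begin{equation}\label{eq:HJ}
dh+\tfrac12h_x^2\,dt=\cL h\,dt+dV,
\end{equation}
and $\Lambda$ annihilates affine functions. Let $\cX$ be the space of smooth functions on $\R$ with $1$-periodic derivative. For $\phi\in\cX$, we write $S_{s,t}\phi$ for the solution at time $t$ with $h(s)=\phi$, and $S_t=S_{0,t}$. For a fixed regularization the solution is smooth in $x$, and $u$ and its derivatives have all moments. Indeed, the maximum principle for $u-\rho*W$ bounds $\|u\|_\infty$ by the exponential of a norm of a Gaussian process, and parabolic regularity bounds the derivatives polynomially.

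Let $L$ be the symmetric L\'evy process with generator $\cL$ from Section~\ref{app:levy}. It is independent of $W$, and $\hP,\hE$ refer to $L$ alone. The \emph{backward process} of a solution $h$, started at $(t,x)$, is
\[
X_r=x+Y_r+L_r,\qquad Y_r=-\int_0^ru(t-r',X_{r'})\,dr'.
\]
Put $P_{t,s}f(x)=\hE f(X_{t-s})$. We write $P^\phi_{t,s}$ to indicate that $h(s)=\phi$. If $\tilde h$ is another solution of \eqref{eq:HJ}, then $w=\tilde h-h$ satisfies $w_t+uw_x-\cL w=-w_x^2/2\le0$. Therefore
\begin{equation}\label{eq:comp}
P^\psi_{t,s}(\psi-\phi)\le S_{s,t}\psi-S_{s,t}\phi\le P^\phi_{t,s}(\psi-\phi).
\end{equation}
So $S_{s,t}$ is monotone, concave, commutes with constants, and is a contraction in the supremum norm. Its derivative at $\phi$ is $P^\phi_{t,s}$. By contraction it suffices to treat smooth data, since our estimates depend on the data only through bounds on $\phi'$.

Galilean invariance takes the form
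\begin{equation}\label{eq:gal}
S_t(\phi+c\,\cdot)(x)=cx-c^2t/2+S^{(c)}_t\phi(x-ct),
\end{equation}
where $S^{(c)}$ is driven by $dW(t,\cdot+ct)$. This noise has the same law as $W$. Hence $\Phi=\E S_t\phi$ satisfies
\begin{equation}\label{eq:mean}
\E S_t\big(\phi(\cdot+y)+c\,\cdot\big)(x)=cx-c^2t/2+\Phi(x+y-ct).
\end{equation}
Concavity in $c$ and differentiation in $y$ give
\begin{equation}\label{eq:ole}
\partial_x\E u(t)\le 1/t,\qquad \E u(t)=\E P_{t,0}\phi',\qquad |\E u(t)|\le\Lip\phi .
\end{equation}

We fix some conventions. Constants $C$ may depend on $\nu$ and $T$, but never on the regularization. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $u_I$ for the average of $u$ over an interval $I$, and
\[
[h]_{J,\tau}=\sup\Big\{\frac{|h(y)-h(y')|}{(\tau|y-y'|)^{1/2}}:\ y,y'\in J,\ 0<|y-y'|\le\tau\Big\}.
\]
Statements for deterministic data are applied to $\F_s$-measurable data at time $s$ by conditioning.

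\section{The viscous approximation}\label{sec:visc}

In this section $h=S_t\phi$ with $\phi\in\cX$ deterministic, and $u=h_x$.

\subsection{The Malliavin derivative and an exponential estimate}
Differentiating \eqref{eq:HJ} along Cameron--Martin shifts gives, for $s<t$ and $k\in L^2_0(\T)$,
\begin{equation}\label{eq:mall}
D_sh(t)[k]=P_{t,s}(\partial_x^{-1}\rho*k),\qquad D_su(t)[k]=\cT_{s,t}(\rho*k).
\end{equation}
Here $\cT_{s,t}$ is the solution operator of the linearized equation $v_t+(uv)_x=\cL v$; compare \cite[\S 3.2]{KS}. It preserves positivity and mass, so its adjoint $\cT_{s,t}^*$ is a Markov operator.

\begin{lemma}\label{lem:exp}
Let $\psi_0\in L^\infty(\T)$, and let $\psi_\theta$ be the entropy solution of $\partial_\theta\psi=\partial_x(\psi^2/2)$ with this datum. Then
\[
\log\E e^{\langle u(t),\psi_0\rangle}\le\langle\E u(t),\psi_{t^2/2}\rangle+\frac12\int_0^t\|\psi_{s^2/2}\|_{L^2}^2\,ds .
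\]
\end{lemma}

\begin{proof}
Put $U_s=\E[u(t)|\F_s]$ and $\psi^s=\psi_{(t-s)^2/2}$. The function $\cT_{s,t}1$ is the derivative of $\partial_xS_{s,t}(h(s)+c\,\cdot)$ at $c=0$. So \eqref{eq:mean} gives
\[
\E[\cT_{s,t}1|\F_s]=1-(t-s)\partial_xU_s .
\]
Consider the martingale $\mathcal M=\int\langle dU_s,\psi^s\rangle$. By the Clark--Ocone formula, \eqref{eq:mall}, and the inequality $(\cT^*\psi)^2\le\cT^*(\psi^2)$,
\[
\frac{d\langle\mathcal M\rangle_s}{ds}\le\E\big[\|\cT^*_{s,t}\psi^s\|_{L^2}^2\,\big|\,\F_s\big]\le\big\langle(\psi^s)^2,\,1-(t-s)\partial_xU_s\big\rangle .
\]
The martingale $U$ is continuous in $H^1$, and $\psi^s$ is Lipschitz in $s$ with values in $H^{-1}$. The product rule yields
\begin{align*}
\langle u(t),\psi_0\rangle-\langle\E u(t),\psi_{t^2/2}\rangle
&=\mathcal M_t+\frac12\int_0^t(t-s)\langle\partial_xU_s,(\psi^s)^2\rangle\,ds\\
&\le\mathcal M_t-\frac12\langle\mathcal M\rangle_t+\frac12\int_0^t\|\psi^s\|_{L^2}^2\,ds .
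\end{align*}
It remains to use $\E\exp(\mathcal M_t-\frac12\langle\mathcal M\rangle_t)\le1$.
\end{proof}

\begin{corollary}\label{cor:slopes}
Let $p\ge2$, $0<t\le T$, $0<r\le1$, and $\Gamma=p^{1/3}\log(2+pt/r)+pt$.
\begin{itemize}
\item[(i)] If $|I|\ge r$, then $\|(|u_I(t)|-m)_+\|_p\le C\Gamma$, where $m$ is the supremum of $|\E u(t)|$ on the $Cpt$-neighbourhood of $I$.
\item[(ii)] Let $I$ lie to the left of $I'$. Suppose both have length at least $r$ and lie in an interval of length $z\le1/2$. Then $\|(u_{I'}(t)-u_I(t)-z/t)_+\|_p\le C\Gamma$, whatever the datum is.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\lambda=p^{2/3}$. Take for $\psi_0$ the periodization of $\pm\lambda1_I/|I|$ in (i), and of $\lambda(1_{I'}/|I'|-1_I/|I|)$ in (ii). By \eqref{eq:burg},
\[
\|\psi_{s^2/2}\|_{L^1}\le2\lambda,\qquad\|\psi_{s^2/2}\|_\infty\le C\min\{\lambda/r,\ \lambda^{1/2}/s+\lambda\}.
\]
So the integral in Lemma~\ref{lem:exp} is at most $C\lambda\Gamma$.

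In (i), $\psi_\theta$ has one sign, has mass $\lambda$, and spreads by at most $Cpt$ up to $\theta=t^2/2$. Thus $\langle\E u(t),\psi_{t^2/2}\rangle\le\lambda m$. In (ii), $\psi_0$ has a periodic primitive $\Psi_0\le0$ with $\|\Psi_0\|_{L^1}\le\lambda z$. The solution of $\partial_\theta\Psi=\Psi_x^2/2$ satisfies $\Psi_0\le\Psi_\theta\le0$. By \eqref{eq:ole},
\[
\langle\E u(t),\psi_\theta\rangle=\langle\partial_x\E u(t),-\Psi_\theta\rangle\le\lambda z/t .
\]
Finally, $\log\E e^{\lambda Z}\le K$ with $K\ge0$ implies $\|Z_+\|_p\le(K+Cp)/\lambda$.
\end{proof}

\subsection{Displacement of the backward process}
From now on $\delta=0.45$.

\begin{lemma}\label{lem:disp}
Let $20\le p\le A$, $\eps\le\sigma\le1/p$, and $x_0\in\R$. Suppose
\[
|\phi'(x)|\le\omega(x):=A+\big(\dist(x-x_0,\mathbb Z)/\sigma\big)^\delta .
\]
For $0<t\le\sigma$, let $Q_t$ be the least number such that the backward processes started at $(t,x)$, $x\in\R$, satisfy
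\[
\big(\hE|Y_{r'}-Y_r|^2\big)^{1/2}\le Q_t\,\sigma\,\omega(x)\big((r'-r)/t\big)^{2/3},\qquad0\le r<r'\le t .
\]
Then $\|Q_t\|_p\le C$, and
\begin{equation}\label{eq:fluct}
\|h(t,x)-V(t,x)-\E h(t,x)\|_{2p}\le C\sigma(p\,\omega(x))^{1/2}.
\end{equation}
The constant does not depend on $p$, $A$, or $\sigma$.
\end{lemma}

\begin{proof}
The number $D=1+\sup_{t\le\sigma}\|Q_t\|_p$ is finite, because $u$ has all moments. We shall prove $D\le CD^{10/11}$. Note that $\omega(x+y)\le\omega(x)+(|y|/\sigma)^\delta$.

\emph{Step 1 (fluctuations).} For $0\le s-r<s\le\sigma$, put $\bar h=\E[h(s)|\F_{s-r}]$ and
\[
\mathcal R=h(s)-\bar h-V(s)+V(s-r).
\]
By \eqref{eq:mall}, the Malliavin derivative of $h(s,x)-V(s,x)$ at time $s'$ is the functional $k\mapsto\hE\int_x^{X_{s-s'}}\rho*k$. As $k$ has mean zero, we may integrate along the shortest arc of $\T$. By \eqref{eq:levy}, the squared norm of this functional is at most
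\[
2\int_0^\infty\hP(|X_{s-s'}-x|\ge y)^2\,dy\le C(\hE|Y_{s-s'}|+\sigma)\le C\sigma\omega(x)(1+Q_s).
\]
Hence \eqref{eq:CO} gives
\begin{equation}\label{eq:R}
\|\mathcal R(x)\|_{2p}\le C(p\,r\sigma\,\omega(x)D)^{1/2}.
\end{equation}

\emph{Step 2 (mean displacement).} Let $r\le\vt\sigma$ with $\vt\le1$. Put $b(y)=\hE Y_r$ for the process started at $(s,y)$. Fix $y$, write $\omega=\omega(y)$, and set
\[
z=\sigma\vt^{3/4}\omega^{1/2},\qquad H(c)=S_{s-r,s}(h(s-r)+c\,\cdot)(y)-cy .
\]
By \eqref{eq:comp}, $H(c)-H(0)\le c\,b(y)$. We use this with $c=\pm z/r$. By \eqref{eq:gal},
\[
H(0)-H(c)=\frac{z^2}{2r}+\bar h(y)-\bar h(y-cr)+G+\mathcal R(y)-\mathcal R^{(c)}(y-cr).
\]
Here $\mathcal R^{(c)}$ has the law of $\mathcal R$. The variable $G$ is the difference of the integrals of $dV$ along two lines that stay within distance $z$, so it is centred Gaussian with variance at most $Crz$.

The increment of $\bar h$ is $\pm z\E[u_I(s)|\F_{s-r}]$, where $|I|=z$ and $y$ is an endpoint of $I$. On the $Cp\sigma$-neighbourhood of $I$ the weight is at most $C\omega$. There, \eqref{eq:ole} and \eqref{eq:levy} give $|\E u(s)|\le C\omega D^\delta$. By Corollary~\ref{cor:slopes}(i), $|u_I(s)|$ exceeds this bound by a variable whose $L^{2p}$ norm is at most $C\omega^{1/2}\vt^{-1/4}$. Now multiply by $r/z$, and use \eqref{eq:R} and $p\le\omega$. We obtain
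\[
|b(y)|\le C\sigma\vt^{3/4}D^{1/2}\big(\omega(y)+\omega(y)^{1/2}Z(y)\big),\qquad\|Z(y)\|_{2p}\le1 .
\]
The function $y+b(y)$ is nondecreasing, since its derivative is $\cT_{s-r,s}1$. So it suffices to control $b$ on a grid in $\T$ of mesh comparable to $\sigma\vt$. On this grid $\sum\omega(y)^{-p}\le C/\vt$. Therefore
\begin{equation}\label{eq:b}
\big\|\sup_y|b(y)|/\omega(y)\big\|_{2p}\le C\sigma D^{1/2}\vt^{3/4-1/(2p)} .
\end{equation}

\emph{Step 3 (martingale decomposition).} Fix $t$. For a dyadic subinterval $I$ of $[0,t]$ of level $i$, let $b_I$ be the mean displacement during $I$, as a function of the position at the left endpoint of $I$. Put
\[
\Xi=\sup_{I,y}\frac{2^{2i/3}|b_I(y)|}{\sigma\omega(y)} .
\]
There are $2^i$ intervals of level $i$, and $3/4-1/p>2/3$. So \eqref{eq:b} gives $\|\Xi\|_{2p}\le CD^{1/2}$.

Start the process at $(t,x)$, and let $\beta_I$ be $b_I$ evaluated along it. By \eqref{eq:levy},
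\[
(\hE\beta_I^2)^{1/2}\le C\,\Xi\,\sigma\,2^{-2i/3}\omega(x)(1+Q_t^\delta).
\]
If $I_1,I_2$ are the halves of $I$, the variables $\beta_{I_1}+\beta_{I_2}-\beta_I$ of one level are martingale differences under $\hP$. Since $u$ is bounded, the sum of $\beta_I$ over the level $i$ subintervals of $I_0$ tends in $L^2(\hP)$ to the increment of $Y$ over $I_0$. If $I_0$ has level $j$, the $L^2(\hP)$ norm of this increment is therefore at most
\[
C\,\Xi\,\sigma\omega(x)(1+Q_t^\delta)\sum_{i\ge j}2^{(i-j)/2}2^{-2i/3}\le C\,\Xi\,\sigma\omega(x)(1+Q_t^\delta)2^{-2j/3}.
\]
Decomposing an arbitrary interval into dyadic ones gives $Q_t\le C\Xi(1+Q_t^\delta)$. Hence $Q_t\le C(1+\Xi)^{20/11}$, and $D\le CD^{10/11}$. Thus $D\le C$, and \eqref{eq:fluct} follows from \eqref{eq:R}.
\end{proof}

Put $f(t)=\E S_t0(x)$, which does not depend on $x$. By \eqref{eq:comp}, $\E S_t\phi-f(t)$ lies between $\E P^\phi_{t,0}\phi$ and $\E P^0_{t,0}\phi$. So if $\Lip\phi\le A$ in Lemma~\ref{lem:disp}, then, taking $x_0=x$,
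\begin{equation}\label{eq:crude}
\|S_t\phi(x)-\phi(x)-V(t,x)-f(t)\|_p\le C\sigma A\big(A+\log(1/\sigma)\big),\qquad t\le\sigma .
\end{equation}

\section{Convergence of the approximations}\label{sec:conv}

\begin{theorem}\label{thm:main}
For every $\nu>0$ and $u_0\in L^\infty(\T)$, equation \eqref{eq:main} has a unique solution in the sense of Definition~\ref{def:sol}. If $u,\tilde u$ are the solutions with data $u_0,\tilde u_0$, then $u(t)-\tilde u(t)$ is a measure of total variation at most $\|u_0-\tilde u_0\|_{L^1}$.
\end{theorem}

The proof is given in Section~\ref{sec:end}. Until then, $S^1,S^2$ are the operators for two regularizations of order $\eps$, driven by the same $W$. We let $\mu(\tau)\tau$ be a median of $S^2_\tau0(0)-S^1_\tau0(0)$. When the two operators are interchanged, we use $-\mu(\tau)$.

\subsection{Comparison with flat data}
Put $\delta'=0.44<\delta$.

\begin{lemma}\label{lem:steer}
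For all $K,\eta>0$ there exist $\pi_0,\eps_0>0$ with the following property. Let $\tau\le\eps_0$ and $\eps\le\eps_0\tau$. Suppose $\phi\in\cX$ and $x,c\in\R$ satisfy
\[
[\phi-c\,\cdot]_{J,\tau}\le K(|J|/\tau)^{\delta'}
\]
for all intervals $J$ centred at $x-c\tau$ with $|J|\ge2\tau$. Then
\[
\PP\big(S^2_\tau\phi(x)-S^1_\tau\phi(x)\le(\mu(\tau)+\eta)\tau\big)\ge\pi_0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:gal} we may assume $c=x=\phi(0)=0$. Put $d(y)=\dist(y,\mathbb Z)$ and $\omega=1+(d/\tau)^\delta$. We use small parameters $\theta,\vt$. Constants $C_\theta$ depend on $\theta$ and $K$.

\emph{Step 1 (splitting the datum).} Since $\delta'<\delta$, there is $B=B(\theta,K)$ such that the oscillation of $\phi$ on $[y-\tau,y+\tau]$ is at most $\theta\tau\omega(y)$ whenever $d(y)\ge B\tau$. On $[-B\tau,B\tau]$, the H\"older bound lets us approximate $\phi$ within $\theta\tau$ by a $C_\theta$-Lipschitz function. Continue this function with slopes $\pm\theta$ until it vanishes, then smooth and periodize it. For $\eps_0$ small, this gives a smooth periodic $\psi$, supported in $\{d\le C_\theta\tau\}$, with $\Lip\psi\le C_\theta$. The remainder $\chi=\phi-\psi$ satisfies
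\begin{equation}\label{eq:chi}
|\chi(y)-\chi(y')|\le C\theta\tau\omega(y),\qquad|y-y'|\le\tau .
\end{equation}
Mollifying $\chi-C\theta\tau\omega$ at scale $\tau$ gives $\chi^-\in\cX$ with $\chi-C\theta\tau\omega\le\chi^-\le\chi$ and $|\partial_x\chi^-|\le C\theta\omega$.

\emph{Step 2 (removing $\psi$ by a source).} Let $S$ be $S^1$ or $S^2$. Let $\hat h$ solve \eqref{eq:HJ} with datum $\phi$ and the additional source $-\psi/(\vt\tau)$ during $[0,\vt\tau]$. For $s\le\vt\tau$, let $e_s$ be the larger of $\|P^0_{s,0}\psi-\psi\|_\infty$ and $\|P^{2\psi}_{s,0}\psi-\psi\|_\infty$. Let $\bar e$ be the average of $e_s$ over $[0,\vt\tau]$. We claim that
\begin{equation}\label{eq:sand}
P^{2\chi^-}_{\tau,0}\chi^--\bar e\le\hat h(\tau)-S_\tau0\le P^0_{\tau,0}\chi+\bar e .
\end{equation}
The upper bound follows as in \eqref{eq:comp}, by linearizing around $S_t0$.

For the lower bound, let $h^s$ be the solution with datum $2\psi$ from which $2\psi$ is subtracted at time $s$. By \eqref{eq:comp}, $h^s(\tau)\ge S_\tau0-2e_s$. Since $h_x^2$ is convex in $h_x$, the function
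\[
\frac12S_t(2\chi^-)+\frac1{2\vt\tau}\int_0^{\vt\tau}h^s(t)\,ds
\]
is a subsolution of the equation for $\hat h$. Its initial value is $\chi^-+\psi\le\phi$, so it lies below $\hat h$. Applying \eqref{eq:comp} to $S_\tau(2\chi^-)$ proves \eqref{eq:sand}.

\emph{Step 3 (estimates).} Let $L^0$ be the jump part of $L$. Its law is the same for both regularizations. For either backward process in \eqref{eq:sand}, started at $(\tau,0)$, write $X_\tau=L^0_\tau+Y'$. Lemma~\ref{lem:disp}, with $\sigma=\tau$ and $p=A=20$, gives $\E\hE|Y'|^2\le C\tau^2$. By \eqref{eq:chi}, both $\chi(X_\tau)$ and $\chi^-(X_\tau)$ differ from $\chi(L^0_\tau)$ by at most
\[
C\theta\tau(1+|Y'|/\tau)\big(1+(|L^0_\tau|+|Y'|)/\tau\big)^\delta .
\]
This has expectation at most $C\theta\tau$, by Cauchy--Schwarz and \eqref{eq:levy}.

Next, the support and Lipschitz properties of $\psi$ imply
\[
|\psi(y+w)-\psi(y)|\le C_\theta\tau\min\{1,\,|w|/(\tau+d(y))\}.
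\]
For $\eps_0\le\vt$, Lemma~\ref{lem:disp} with $\sigma=\vt\tau$, $p=20$ and $A=C_\theta$ gives
\[
(\hE Y_s^2)^{1/2}\le C_\theta Q_s\vt^{1/2}(\tau+d(y))
\]
for all starting points $(s,y)$. Together with \eqref{eq:levy}, this yields $\E\bar e\le C_\theta\vt^{1/2}\tau$. Hence
\begin{equation}\label{eq:hat}
\E\big|\hat h(\tau,0)-S_\tau0(0)-\hE\chi(L^0_\tau)\big|\le(C\theta+C_\theta\vt^{1/2})\tau .
\end{equation}

\emph{Step 4 (change of measure).} Shift $W(t)$ by $-\min\{t,\vt\tau\}\psi'/(\vt\tau)$. The squared Cameron--Martin norm of this shift is at most $C_\theta/\vt$. The shift turns $S^j_\tau\phi$ into $\hat h^j(\tau)$, up to a constant common to $j=1,2$ and an error $\|\rho^j*\psi-\psi\|_\infty\le C_\theta\eps$.

Choose $\theta$, then $\vt$, then $\eps_0$ small. By \eqref{eq:hat} and the definition of the median, the event in the lemma has probability at least $1/4$ after the shift. Now apply \eqref{eq:CM}.
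\end{proof}

\subsection{Scales and crude bounds}
Fix $T$ and $\eta\in(0,1)$. Let $n$ be the hundredth power of an integer, large in terms of $\nu,T,\eta$. For $0\le i\le n$, put
\[
p_*=n^{1.01},\qquad\sigma_i=n^{50(i-n)-10},\qquad M_i=(2n-i)n^{0.34},\qquad q_i=n^{100i}e^{-p_*}.
\]
Assume $\eps\le\sigma_0$. We say that a statement holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $e^{-p_*}$.

A bound $\|Z\|_p\le B$ gives $\PP(|Z|>e^2B)\le e^{-2p}$. All grids below have $n^{O(n)}=e^{o(p_*)}$ points. So bounds in $L^{p_*}$ hold simultaneously on these grids w.o.p., with a larger constant.

If $1/r$ is an integer, let $\Pi_rh\in\cX$ be the piecewise linear interpolant of $h$ on $r\mathbb Z$, mollified at scale $r$.

\begin{lemma}\label{lem:interp}
Let $\phi\in\cX$ with $\Lip\phi\le n^{1.35}$, and let $t\le T$, $r\ge n^{-6}\sigma_0$, and $h=S^j_t\phi$. The following hold w.o.p.
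\begin{itemize}
\item[(i)] $[h]_{\R,r}\le n^{1.4}$. Hence $\|h-\Pi_rh\|_\infty\le n^2r$ and $|h(y)-h(y')|\le n^2(|y-y'|+r)$.
\item[(ii)] $\Lip\Pi_rh\le\Lip\phi+Cp_*^{1/3}\log(2+p_*t/r)+Cp_*t$.
\item[(iii)] Given $z$ with $r\le z\le\min\{t,n^{60}r,1/p_*\}$, we have $(\Pi_rh)'(y')-(\Pi_rh)'(y)\le n^{0.34}$ whenever $y\le y'\le y+2z$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from Corollary~\ref{cor:slopes}(i) with $p=p_*$, using \eqref{eq:ole} and \eqref{eq:chain}. For (iii), apply Corollary~\ref{cor:slopes}(ii) on the time interval $[t-z,t]$ to pairs of grid cells. Note that $p_*^{1/3}\log n=o(n^{0.34})$, and that mollification preserves the inequality.
\end{proof}

\begin{lemma}\label{lem:start}
Let $\sigma\in\{\sigma_0,\sigma_n\}$, $s\le\sigma$, and $\Lip\phi\le M_0$. Then w.o.p.
\[
\|S^2_s\phi-S^1_s\phi-f^2(s)+f^1(s)\|_\infty\le n^3\sigma .
\]
\end{lemma}

\begin{proof}
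Use \eqref{eq:crude} with $p=p_*$ and $A=M_0=2n^{1.34}$ on a grid of mesh $n^{-6}\sigma$. Between grid points use Lemma~\ref{lem:interp}(i). The Gaussian variable $V^2(s,x)-V^1(s,x)$ has variance at most $Cs\eps\le C\sigma^2$.
\end{proof}

We say that $\mathrm H_i(a)$ holds for the ordered pair $(S^1,S^2)$ if
\[
\PP\Big(\sup_x\big(S^2_{\sigma_i}\phi-S^1_{\sigma_i}\phi\big)>a\sigma_i\Big)\le q_i\quad\text{for all $\phi\in\cX$ with }\Lip\phi\le M_i .
\]
By Lemma~\ref{lem:start}, there are $a_0,a_0'$ with $a_0+a_0'=2n^3$ such that $\mathrm H_0(a_0)$ holds for $(S^1,S^2)$ and $\mathrm H_0(a_0')$ holds for $(S^2,S^1)$.

In the next two subsections $i<n$ is fixed, and we use the notation
\begin{gather*}
\sigma=\sigma_i,\quad r=n^{-6}\sigma,\quad\tau=n^{40}\sigma,\quad\ell=n^{0.5}\tau,\quad z=n^5\tau,\quad t=n^{10}\tau=\sigma_{i+1},\\
A=n^{0.35},\quad N=n^{0.45},\quad R=n^{0.9},\quad p_0=n^{0.01},\quad\mu=\mu(\tau),\quad\Pi=\Pi_r .
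\end{gather*}
\emph{Grid times} are multiples of $\sigma$. Bounds in $L^{p_0}$ hold simultaneously at polynomially many points, outside an event of probability $e^{-p_0}$. Positive constants $c_\eta$ depend only on $\eta$ and $\nu$.

\subsection{Hitting the favourable points}
Given $\phi\in\cX$, put $h(s)=S^2_s\phi$. For grid times $s\in[\tau,\ell]$ define
\[
e_s=h(s)-S^1_{s-\tau,s}h(s-\tau),\qquad G_s=\{y:e_s(y)\le(\mu+\eta/2)\tau\}.
\]

\begin{lemma}\label{lem:hit}
Suppose $\Lip\phi\le M_0$ and $|\phi'-c|\le A$ on $[x_0-z/3,x_0+z/3]$ for some $c$. With probability at least $1-n^{-20}$, the following holds for all $x$ with $|x-x_0|\le\tau$. The backward process of $S^1_s\phi$ started at $(\ell,x)$ satisfies
\[
\hP\big(X_{\ell-s}\in G_s\text{ for some grid time }s\in[\tau,\ell]\big)\ge c_\eta\,\ell/(R\tau).
\]
\end{lemma}

\begin{proof}
We have $|c|\ell=o(z)$. By \eqref{eq:gal} we may thus assume $c=x_0=0$, $|\phi'|\le A$ on $[-z/4,z/4]$, and $\Lip\phi\le n^{1.35}$. Since $(z/4\ell)^\delta\ge n^{1.35}$, Lemma~\ref{lem:disp} applies on the time scale $\ell$, with this $A$ and with $p=p_0$.

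\emph{Step 1 (bounds on the slopes).} By \eqref{eq:ole}, Lemma~\ref{lem:disp}, and Markov's inequality, $|\E h_x(s,y)|\le A+1$ for $|y|\le3z/16$ and $s\le\ell$. Let $\mathcal A_s\in\F_s$ be the event
\[
[h(s)]_{[-z/8,z/8],\tau}\le CA,\qquad[h(s)]_{\R,\tau}\le n^{1.4}.
\]
By Corollary~\ref{cor:slopes}(i), \eqref{eq:chain}, and Lemma~\ref{lem:interp}(i), $\mathcal A_s$ holds at all grid times $s\le\ell$ outside an event of probability $2e^{-p_0}$.

\emph{Step 2 (flat points).} Fix a grid time $s\in[\ell/2,\ell)$. Put $s'=s-\tau$ and $u=h_x(s')$, and let $\E'$ denote expectation given $\F_{s'-N\tau}$. For $y\in\cW'=[3R\tau,4R\tau]$ and $j\ge0$, put
\[
c(y)=u_{[y,y+\tau]},\qquad J_j=[y-2^j\tau,y+2^j\tau],\qquad g_j(y)=[h(s')-c(y)\,\cdot]_{J_j,\tau}.
\]
Call $y$ \emph{flat} if $g_j(y)\le K2^{\delta'j}$ for all $j$, where $K\ge1$ is chosen below.

On $\mathcal A_{s'}$ this inequality is automatic for $2^j>n^{0.8}$. Indeed, if $J_j\subset[-z/8,z/8]$, then $g_j\le CA\le n^{0.8\delta'}$. Otherwise $2^{\delta'j}\ge n^2$.

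Let $2^j\le n^{0.8}$. Denote by $J_j^-,J_j^+$ the translates of $J_j$ adjacent to it on the left and right, and put $d_j(y)=u_{J_j^-}-u_{J_j^+}$. We apply Corollary~\ref{cor:slopes}(ii) with $p=8$ on the last $\min\{2^j,N\}\tau$ units of time before $s'$. It bounds $u_I-u_{J_j^-}$ and $u_{J_j^+}-u_I$ from above for all dyadic subintervals $I$ of $J_j$, and it bounds $-d_j$ from above. With \eqref{eq:chain} we obtain
\[
g_j(y)\le C|d_j(y)|+\Gamma_j(y),\qquad\E'\big[\Gamma_j(y)+(d_j(y))_-\big]\le C\big(2^{j/4}+2^j/N\big),
\]
where $\Gamma_j\ge0$. The function $d_j$ is a difference of two translates of a moving average of $u$. So $|\int_{\cW'}d_j|\le CA2^j\tau$ on $\mathcal A_{s'}$. Since $|d_j|=d_j+2(d_j)_-$,
\[
\E'\Big[\frac{1_{\mathcal A_{s'}}}{|\cW'|}\int_{\cW'}\sum_{2^j\le n^{0.8}}2^{-\delta'j}g_j\,dy\Big]\le C+Cn^{0.8(1-\delta')}\Big(\frac1N+\frac AR\Big)\le C .
\]
Thus we can fix $K$, independent of $n$, such that
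\begin{equation}\label{eq:flat}
\E'\big[1_{\mathcal A_{s'}}\,|\{y\in\cW':y\text{ is not flat}\}|\big]\le|\cW'|/2 .
\end{equation}

\emph{Step 3 (density of favourable points).} Put $\cW=[2R\tau,5R\tau]$ and $G'_s=\{e_s\le(\mu+\eta/4)\tau\}$. On $\mathcal A_{s'}$, associate to each flat $y$ the interval of length $2\tau$ centred at $y+c(y)\tau$. It lies in $\cW$. At each of its points, Lemma~\ref{lem:steer} applies to the datum $h(s')$, with slope $c(y)$ and constant $CK$.

If the intervals of two flat points $y,y'$ meet, then
\[
|y-y'|/\tau\le2+|c(y)-c(y')|\le2+CK(1+|y-y'|/\tau)^{\delta'},
\]
so $|y-y'|\le C\tau$. By Fubini's theorem, the measure of the union of these intervals is at least $1/C$ times the measure of the set of flat points.

Define $Z_s=|G'_s\cap\cW|/|\cW|$ on $\mathcal A_{s'}$, and $Z_s=1$ otherwise. Then $Z_s$ is $\F_s$-measurable, and Lemma~\ref{lem:steer} and \eqref{eq:flat} give $\E'Z_s\ge c_\eta$. The time lag here is $(N+1)\tau$, while $\ell/(N\tau)=n^{0.05}$. By \eqref{eq:azuma} and Step 1, outside an event of probability $3e^{-p_0}$,
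\begin{equation}\label{eq:dens}
\sum_{s\in[\ell/2,\ell)}\sigma\,|G'_s\cap\cW|\ge c_\eta\,\ell R\tau,
\end{equation}
where the sum runs over grid times.

Finally, apply Lemma~\ref{lem:interp}(i) to $h(s)$ and to $S^1_{s',s}\Pi h(s')$. It shows that w.o.p.\ $|e_s(y)-e_s(y')|\le Cn^2(|y-y'|+r)$. Hence $G_s$ contains the $n^{-3}\tau$-neighbourhood of $G'_s$.

\emph{Step 4 (one jump).} We may assume that $Q_\ell\le C$ for the solution $S^1_s\phi$, since this fails with probability at most $e^{-p_0}$. Let $|x|\le\tau$. Denote by $\Delta L_k,\Delta Y_k$ the increments over $[(k-1)\sigma,k\sigma]$. For $k\sigma\le\ell/2$, let $E_k$ be the event that
\begin{gather*}
|\Delta L_j|<R\tau\ \text{ for all }j<k,\qquad|X_{(k-1)\sigma}|\le R\tau,\\
X_{(k-1)\sigma}+\Delta L_k\in G'_{\ell-k\sigma}\cap\cW .
\end{gather*}
On $E_k$ we have $\Delta L_k\in[R\tau,6R\tau]$, so these events are disjoint. Since $A\ell=o(R\tau)$, the first two conditions hold with $\hP$-probability at least $1/2$. By \eqref{eq:jump} and \eqref{eq:dens},
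\[
\sum_k\hP(E_k)\ge\frac1C\sum_k\frac{\sigma\,|G'_{\ell-k\sigma}\cap\cW|}{(R\tau)^2}\ge\frac{c_\eta\ell}{R\tau}=c_\eta n^{-0.4}.
\]
On the other hand, Lemma~\ref{lem:disp} gives
\[
\sum_k\hP(|\Delta Y_k|>n^{-3}\tau)\le Cn^6\tau^{-2}A^2\ell^2(\sigma/\ell)^{1/3}\le n^{-5}.
\]
If $E_k$ occurs and $|\Delta Y_k|\le n^{-3}\tau$, then $X_{k\sigma}\in G_{\ell-k\sigma}$. This proves the lemma.
\end{proof}

\subsection{Improvement from one scale to the next}

\begin{proposition}\label{prop:step}
Suppose $\mathrm H_i(a)$ holds. Then $\mathrm H_{i+1}(a+n^{-2})$ holds. If in addition $a-\mu\ge\gamma\ge\eta$, then $\mathrm H_{i+1}(a-c_\eta\gamma/R+n^{-2})$ holds.
\end{proposition}

\begin{proof}
Put $\bar a=a+n^{-3}$ and $M'=M_{i+1}+n^{0.34}/2$.

\emph{Step 1 (one block).} Let $\Lip\psi\le M'$, $h(s)=S^2_s\psi$, and $w(s)=h(s)-S^1_s\psi$. Let $P$ and $X$ belong to the solution $S^1_s\psi$. By \eqref{eq:comp},
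\begin{equation}\label{eq:sub}
w(s)\le h(s)-S^1_{s',s}h(s')+P_{s,s'}w(s'),\qquad s'<s .
\end{equation}
By Lemma~\ref{lem:interp}, w.o.p.\ $\Pi h(s)$ is $M_i$-Lipschitz and within $n^2r=n^{-4}\sigma$ of $h(s)$. We apply $\mathrm H_i(a)$ to this datum. Outside an event of probability $2q_i\ell/\sigma$, we obtain
\[
h(s)-S^1_{s-\sigma,s}h(s-\sigma)\le\bar a\sigma\qquad\text{at all grid times }s\in[\sigma,\ell].
\]
Then $w(\ell-s,X_s)+\bar as$ is a $\hP$-submartingale along grid times. In particular,
\begin{equation}\label{eq:old}
S^2_\ell\psi-S^1_\ell\psi\le\bar a\ell .
\end{equation}

Now stop at the first grid time $\zeta\le\ell-\tau$ with $X_\zeta\in G_{\ell-\zeta}$, if there is one. Apply \eqref{eq:sub} over the next $\tau$ units of time, and then continue with the submartingale. This gives
\[
w(\ell,x)\le\bar a\ell-(\bar a-\mu-\eta/2)\,\tau\,\hP(\zeta\text{ exists}).
\]
Suppose $a-\mu\ge\gamma\ge\eta$. Wherever the conclusion of Lemma~\ref{lem:hit} holds, we get
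\begin{equation}\label{eq:new}
S^2_\ell\psi(x)-S^1_\ell\psi(x)\le(\bar a-c_\eta\gamma/R)\ell .
\end{equation}

\emph{Step 2 (telescoping).} Let $\Lip\phi\le M_{i+1}$. For $0\le k\le K:=t/\ell$, put
\[
s_k=k\ell,\qquad\phi_k=\Pi S^1_{s_k}\phi,\qquad D_k=S^2_{s_k,s_{k+1}}\phi_k-S^1_{s_k,s_{k+1}}\phi_k .
\]
Let $P^k$ denote the kernels of the solution $S^2_{s_{k+1},s}\phi_{k+1}$, $s\ge s_{k+1}$. Write $\Delta_zg(y)=g(y+z)+g(y-z)-2g(y)$. Outside an event of probability $n^{60}q_i$, the following hold for all $k$.
\begin{itemize}
\item[(a)] $\|\phi_k-S^1_{s_k}\phi\|_\infty\le n^2r$, $\Lip\phi_k\le M'$, and $D_k\le\bar a\ell$.
\item[(b)] If $s_k\ge z$, then $\phi_k'(y')-\phi_k'(y)\le n^{0.34}$ for $y\le y'\le y+2z$.
\item[(c)] $|\Delta_z(\phi_{k+1}-\phi_k)|\le z$.
\item[(d)] The backward process of $P^k$, started at any $(t,x)$, satisfies $\hE Y_s^2\le CM_0^2t^2$ for all $s\le t-s_{k+1}$.
\end{itemize}
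Here (a) and (b) follow from Lemma~\ref{lem:interp} and \eqref{eq:old}. For (c), use \eqref{eq:crude} on the time scale $\ell$ at the points of $r\mathbb Z$. Its error is $O(n^3\ell)=o(z)$, and the contribution of $V^1$ is $O((p_*z\ell)^{1/2})=o(z)$. For (d), use Lemma~\ref{lem:disp} on the time scale $t$, with $p=p_*$, $A=M_0$, and $x_0\in t\mathbb Z$.

By (a) and \eqref{eq:comp},
\[
S^2_{s_k,t}\phi_k-S^2_{s_{k+1},t}\phi_{k+1}\le P^k_{t,s_{k+1}}D_k+2n^2r .
\]
Summing over $k$, we find
\begin{equation}\label{eq:tele}
S^2_t\phi-S^1_t\phi\le\sum_{k<K}P^k_{t,s_{k+1}}D_k+n^{-3}t .
\end{equation}
With (a), this proves the first assertion. For the rest of the proof, assume $a-\mu\ge\gamma\ge\eta$.

\emph{Step 3 (backward processes avoid large shocks).} Put $c=n^{0.33}$ and $\hat\sigma=z/c$. For $\Lip\psi\le M'$, define
\[
\Theta=S^2_{\hat\sigma}\big(\psi(\cdot+z)+c\,\cdot\big)+S^2_{\hat\sigma}\big(\psi(\cdot-z)-c\,\cdot\big)-2S^2_{\hat\sigma}\psi .
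\]
By \eqref{eq:comp}, $P^\psi_{\hat\sigma,0}\Delta_z\psi\ge\Theta$, and by \eqref{eq:mean}, $\E\Theta=-cz$. The three terms $V^2(\hat\sigma,y)$ cancel in $\Theta$, so \eqref{eq:fluct} gives
\[
\|\Theta(y)+cz\|_{p_0}\le C(p_0M_0)^{1/2}\hat\sigma\le Cn^{0.345}z .
\]
Fix $x_0\in t\mathbb Z$ and put $\mathcal N=[x_0-n^2t,x_0+n^2t]$. Use this bound on a grid of mesh $\tau$, and Lemma~\ref{lem:interp}(i) between grid points. With probability $1-o(1)$,
\begin{equation}\label{eq:palm}
P^\psi_{\hat\sigma,0}\Delta_z\psi\ge-Cn^{0.345}z\quad\text{on }\mathcal N .
\end{equation}

Call $y$ \emph{$k$-regular} if the oscillation of $\phi_k'$ on $[y-z/2,y+z/2]$ is at most $A$. Suppose $s_k\ge z$, and that (b) and (c) hold. We claim that
\begin{equation}\label{eq:regular}
\Delta_z\phi_{k+1}(y)\ge-Az/4\quad\Longrightarrow\quad y\text{ is $k$-regular}.
\end{equation}
Let $v_1,\dots,v_4$ be the averages of $\phi'_k$ over the four quarters of $[y-z,y+z]$, from left to right. By (b) and (c),
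\[
v_1-v_4=-2\Delta_z\phi_k(y)/z+v_3-v_2\le A/2+2+n^{0.34}.
\]
By (b) again, $v_4-n^{0.34}\le\phi_k'\le v_1+n^{0.34}$ on the two middle quarters. This proves \eqref{eq:regular}.

\emph{Step 4 (most blocks improve).} Let $\mathcal E_k$ be the event that both of the following hold:
\begin{itemize}
\item[(1)] $D_k\le(\bar a-c_\eta\gamma/R)\ell$ at all $k$-regular points of $\mathcal N$;
\item[(2)] $P^k_{s_{k+1}+\hat\sigma,\,s_{k+1}}\Delta_z\phi_{k+1}\ge-Cn^{0.345}z$ on $\mathcal N$.
\end{itemize}
We declare (1) true if $\Lip\phi_k>M'$, and (2) true if $\Lip\phi_{k+1}>M'$. Then $\mathcal E_k\in\F_{s_k+2\hat\sigma}$.

Apply Lemma~\ref{lem:hit} at those points of $\tau\mathbb Z$ that are within $\tau$ of a $k$-regular point of $\mathcal N$. There are $O(n^{12})$ of them. By \eqref{eq:new} and \eqref{eq:palm}, $\PP(\mathcal E_k|\F_{s_k})\ge3/4$. Since $t/\hat\sigma\ge n^5$, inequality \eqref{eq:azuma} shows that w.o.p., for every $x_0\in t\mathbb Z$, at least half of the events $\mathcal E_k$ occur.

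Assume this and (a)--(d), and let $|x-x_0|\le t$. At least $K/3$ indices $k$ satisfy both $\mathcal E_k$ and $z\le s_k\le t-2\hat\sigma$. Take such a $k$, and run the backward process of $P^k$ from $(t,x)$. By (d) and \eqref{eq:levy}, it lies in $\mathcal N$ at the times $s_{k+1}+\hat\sigma$ and $s_{k+1}$, with $\hP$-probability $1-o(1)$.

By (b), the function $n^{0.34}z-\Delta_z\phi_{k+1}$ is nonnegative. By (2), its mean at the endpoint of the process is at most $Cn^{0.345}z=o(Az)$, given any position in $\mathcal N$ at time $s_{k+1}+\hat\sigma$. Markov's inequality and \eqref{eq:regular} show that the endpoint is a $k$-regular point of $\mathcal N$ with $\hP$-probability at least $1/2$. By (1) and (a),
\[
P^k_{t,s_{k+1}}D_k(x)\le\big(\bar a-c_\eta\gamma/(2R)\big)\ell .
\]
For the other indices we use $D_k\le\bar a\ell$. Inserting these bounds in \eqref{eq:tele} proves the second assertion, with a smaller $c_\eta$. The total exceptional probability is less than $n^{100}q_i=q_{i+1}$.
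\end{proof}

\subsection{Passage to the limit}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1 (iteration).} Suppose $\mathrm H_i(a_i)$ holds for $(S^1,S^2)$ and $\mathrm H_i(a_i')$ holds for $(S^2,S^1)$. Put $w_i=a_i+a_i'$. If $w_i\ge2\eta$, then one of $a_i-\mu$ and $a_i'+\mu$ is at least $\gamma=w_i/2\ge\eta$. Apply Proposition~\ref{prop:step} to both ordered pairs. This gives
\[
w_{i+1}\le\begin{cases}\big(1-c_\eta/(2R)\big)w_i+2n^{-2}&\text{if }w_i\ge2\eta,\\ w_i+2n^{-2}&\text{otherwise}.\end{cases}
\]
Since $w_0=2n^3$ and $n/R=n^{0.1}$, we have for large $n$
\[
w_n\le\max\{2\eta,\ 2n^3e^{-c_\eta n^{0.1}/2}\}+2/n\le3\eta .
\]

\emph{Step 2 (the Cauchy property).} Let $\phi\in\cX$ with $\Lip\phi\le\|u_0\|_\infty$, and take $n\ge\|u_0\|_\infty$. Put $h^j(s)=S^j_s\phi$ and $r=n^{-6}\sigma_n$. By Lemma~\ref{lem:interp}, for $s\le T$ the function $\Pi_rh^j(s)$ is w.o.p.\ $M_n$-Lipschitz and within $n^{-4}\sigma_n$ of $h^j(s)$.

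Apply $\mathrm H_n(a_n)$ along $h^2$ and $\mathrm H_n(a_n')$ along $h^1$. By monotonicity, outside an event of probability $n^{11}q_n$,
\[
-(a'_n+n^{-3})s\le h^2(s)-h^1(s)\le(a_n+n^{-3})s,\qquad s\in\sigma_n\mathbb N\cap[0,T].
\]
For a general $t\le T$, Lemma~\ref{lem:start} shows that the last incomplete step adds at most $Cn^3\sigma_n$ to the oscillation of $h^2-h^1$. Note that $n^{11}q_n\to0$, that $\eta$ is arbitrary, and that the only condition on the regularizations is $\eps\le\sigma_0$. So the oscillation of $h^2(t)-h^1(t)$ tends to zero in probability as $\eps\downarrow0$. The convergence is uniform in $t\le T$, in $\phi$, and in the regularizations.

By Corollary~\ref{cor:slopes}(i) and Kolmogorov's criterion, $\E\|u^{\rho,\kappa}(t)\|^p_{-\alpha}$ is bounded uniformly in $t\le T$ and $(\rho,\kappa)$, for all $p$ and $\alpha$. Interpolation of H\"older seminorms now shows that the approximations are Cauchy in the sense of Definition~\ref{def:sol}. Let $u$ be the limit, which is adapted.

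\emph{Step 3 (continuity in time).} Let $\sigma=t-s\ge\eps$ be small, and interpolate $h(s)$ with a mesh comparable to $\sigma$. By Corollary~\ref{cor:slopes}(i) and \eqref{eq:chain}, the Lipschitz constant of the interpolant is $O(\sigma^{-1/10})$ in every $L^q(\Omega)$. Likewise, its distance to $h(s)$ is $O(\sigma^{9/10})$. Applying \eqref{eq:crude} conditionally on $\F_s$ gives
\begin{equation}\label{eq:time}
\|h(t,x)-h(s,x)-V(t,x)+V(s,x)-f(t-s)\|_p\le C_p(t-s)^{3/4}.
\end{equation}
After subtracting spatial means, this passes to the limit for all small $t-s$. Together with the spatial bounds of Step 2 and Kolmogorov's criterion, it gives a version of $u$ that is continuous in every $C^{-\alpha}$.

Finally, the approximations satisfy the $L^1$ contraction inequality, since $\cT_{s,t}$ is a contraction in $L^1$. The last assertion of the theorem follows by lower semicontinuity.
\end{proof}

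\section{Non-Gaussianity of the solution}\label{sec:ng}

\begin{theorem}\label{thm:nongauss}
Let $u$ be the solution of \eqref{eq:main}, let $t>0$, and let $\psi\in C^\infty(\T)$ be nonzero with mean zero. Then $\langle u(t),\psi\rangle$ has positive variance, and
\[
\log\E e^{\lambda\langle u(t),\psi\rangle}\le2t^{-3}+\big(|\lambda|\,\|\psi\|_\infty\big)^{3/2},\qquad\lambda\in\R .
\]
In particular, $\langle u(t),\psi\rangle$ is not Gaussian.
\end{theorem}

\begin{proof}
Conditioning on the mean $\beta$ of the noise only translates $\psi$. So we may again assume that $W$ has mean zero.

Apply Lemma~\ref{lem:exp} with $\psi_0=\lambda\psi$, and put $m=|\lambda|\|\psi\|_\infty$. By Oleinik's inequality, $\|\psi_\theta\|_\infty\le\min\{m,1/\theta\}$. By \eqref{eq:ole}, the oscillation of $\E u^{\rho,\kappa}(t)$ is at most $1/t$. Hence the first term in Lemma~\ref{lem:exp} is at most $2t^{-3}$. The second is at most
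\[
\frac12\int_0^\infty\min\{m,2s^{-2}\}^2\,ds\le m^{3/2}.
\]
Fatou's lemma gives the stated bound for $u$.

Next, \eqref{eq:time} shows that
\[
\langle u(t),\psi\rangle=\langle u(s),\psi\rangle+\langle W(t)-W(s),\psi\rangle+O((t-s)^{3/4})\quad\text{in }L^2(\Omega).
\]
The first two terms on the right are independent, and the second has standard deviation $(t-s)^{1/2}\|\psi\|_{L^2}$. Taking $s$ close to $t$ shows that the variance is positive. The logarithmic moment generating function of a nondegenerate Gaussian variable grows like $\lambda^2$, which is incompatible with the bound just proved.
\end{proof}

\section{Appendix}\label{sec:app}

\subsection{The L\'evy process}\label{app:levy}
On $\cX$, the operator $\cL$ is the generator of $L=L^0+\sqrt{2\kappa}\,B$. Here $B$ is a Brownian motion, and $L^0$ is the symmetric pure jump process with L\'evy density $\nu\pi/\sin^2(\pi y)$ on $|y|\le1/2$. This density is comparable to $y^{-2}$. For $s,\kappa\le\sigma\le1/2$, separating the jumps larger than $y$ gives the first of the following bounds, and the others follow by integration:
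\begin{equation}\label{eq:levy}
\hP(|L_s|\ge y)\le C\sigma/y,\qquad\hE|L_s|^{2\delta}\le C\sigma^{2\delta},\qquad\hE|L_s|\le C\sigma\log(1/\sigma).
\end{equation}
The same bounds hold for $L^0$.

Now let $C\sigma\le y\le1/20$. With probability at least $\sigma/(Cy)$, exactly one jump in $[0,\sigma]$ is larger than $y/2$ and the rest of $L_\sigma$ is at most $y/2$ in absolute value. Integrating over the size of that jump gives
\begin{equation}\label{eq:jump}
\hP(L_\sigma\in E)\ge\frac{\sigma|E|}{Cy^2},\qquad E\subset[y,6y].
\end{equation}

\subsection{The inviscid Burgers equation}
Periodic entropy solutions of $\partial_\theta\psi=\partial_x(\psi^2/2)$ preserve sign and mean, and their $L^1$ and $L^\infty$ norms do not increase. Their supports spread with speed at most $\|\psi_\theta\|_\infty$. Their primitives are viscosity solutions of $\partial_\theta\Psi=\Psi_x^2/2$. They satisfy Oleinik's inequality $\partial_x\psi_\theta\ge-1/\theta$; see \cite{Daf} for these facts. Comparing $|\psi_\theta|$ with a triangle near its maximum gives
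\begin{equation}\label{eq:burg}
\|\psi_\theta\|_\infty\le\big(2\|\psi_0\|_{L^1}/\theta\big)^{1/2}+2\|\psi_0\|_{L^1}.
\end{equation}

\subsection{Chaining}
Let $J$ be a union of adjacent intervals of length $\tau$. Let $B_k$ be the maximum of $|(h_x)_I|$ over their dyadic subintervals $I$ of length $2^{-k}\tau$. Dyadic decomposition of $[y,y']$ gives
\begin{equation}\label{eq:chain}
[h]_{J,\tau}\le C\sum_{k\ge0}2^{-k/2}B_k .
\end{equation}
We use this together with $\|\max_{j\le m}|Z_j|\|_p\le m^{1/p}\max_j\|Z_j\|_p$.

\subsection{Three probabilistic inequalities}
Let $F$ be $\F_t$-measurable and Malliavin differentiable. The Clark--Ocone formula \cite{Nualart} and the Burkholder--Davis--Gundy inequality give, for $p\ge1$,
\begin{equation}\label{eq:CO}
\|F-\E[F|\F_s]\|_{2p}^2\le Cp\int_s^t\big\|\,\|D_{s'}F\|_{L^2}^2\big\|_p\,ds' .
\end{equation}
If $k$ is a shift with Cameron--Martin norm $\|k\|$, then the Cameron--Martin formula and Cauchy--Schwarz give
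\begin{equation}\label{eq:CM}
\PP(W\in E)\ge e^{-\|k\|^2}\,\PP(W+k\in E)^2 .
\end{equation}
Finally, let $Z_1,\dots,Z_K\in[0,1]$ be adapted to a filtration $\{\mathscr G_k\}$, with $\E[Z_k|\mathscr G_{k-m}]\ge b$ for some $m\le K$. Azuma's inequality, applied in each residue class modulo $m$, gives
\begin{equation}\label{eq:azuma}
\PP\Big(\frac1K\sum_kZ_k<b-\lambda\Big)\le m\exp\big(-\lambda^2\lfloor K/m\rfloor/2\big).
\end{equation}

\end{document}
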